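\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=3cm,right=3cm,bottom=3cm]{geometry}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\ks}{\mathrm{ks}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bP}{\mathbb{P}}

\title[Quasi-canonical Liftings of Hypersurfaces]{Ordinary Hypersurfaces of Large Degree Have No Quasi-canonical Liftings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{quasi-canonical lifting, complex multiplication, $p$-curvature, Dwork module}
\subjclass[2020]{14F30, 14J70, 11G15}

\begin{document}

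\begin{abstract}
We prove that an ordinary smooth hypersurface of dimension $n$ and sufficiently large degree in characteristic $p\ge n+2$ has no quasi-canonical lifting, whatever the ramification of the base. It follows that the $p$-adic cohomology of a hypersurface of large degree with good ordinary reduction is never potentially abelian. In particular, for a fixed odd prime $p$, plane curves with complex multiplication and good ordinary reduction above $p$ have bounded degree. The main step is a Torelli theorem for two liftings at distance exactly $|p|^{1/(p-1)}$.
\end{abstract}

\maketitle

\section{Introduction}

Serre--Tate attached multiplicative parameters to the liftings of an ordinary abelian variety over $\overline{\mathbb F}_p$ \cite{Kat81}. The liftings with complex multiplication (CM) are the quasi-canonical ones, whose parameters are roots of unity. Similar theories exist for K3 surfaces \cite{Del81,Nyg83} and Calabi--Yau varieties \cite{AZ21,BT24,Moo26}, and one would like to know which varieties of general type have such liftings. For curves the question goes back to Katz \cite[p.~138]{Kat81}. Dwork--Ogus \cite{DO86} and Oort--Sekiguchi \cite{OS86} showed that the canonical lifting of a Jacobian need not be a Jacobian, and de Jong--Noot \cite{dJN91} studied the CM liftings of a fixed ordinary curve in connection with Coleman's conjecture. These arguments concern sufficiently general or specially constructed curves. They leave open whether exceptional members with a quasi-canonical lifting continue to exist as the genus grows.

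We answer this question for plane curves in odd characteristic, and for hypersurfaces of any dimension $n$ when $p\ge n+2$: in large degree there are no exceptions. Two difficulties arise. Since the statement is about every ordinary hypersurface, degeneration and monodromy arguments are not available. Moreover, a quasi-canonical lifting may be wildly ramified, and then it is not detected by an obstruction modulo $p^2$.

\medskip

Let $k$ be an algebraically closed field of characteristic $p$, let $W=W(k)$, and let $K$ be a finite extension of $K_0=W[1/p]$ with ring of integers $O$. Let $X\subseteq\bP^{n+1}_k$ be a smooth hypersurface of degree $d$, where $n\ge1$. A \emph{lifting} of $X$ is a smooth hypersurface $\cX\subseteq\bP^{n+1}_O$ with special fibre $X$. If $X$ is ordinary, we call $\cX$ \emph{quasi-canonical} when $\Fil^1H^n_{\rm dR}(\cX_K/K)$ is the part of positive slope of crystalline cohomology (Definition \ref{defn_qc}). Only one step of the Hodge filtration is required to be compatible with Frobenius.

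\begin{thm}[Theorem \ref{thm_main}]\label{intro_main}
Let $p\ge n+2$. There is an integer $d_0=d_0(n,p)$ such that no ordinary smooth hypersurface of dimension $n$ and degree $d\ge d_0$ has a quasi-canonical lifting over any $K$.
\end{thm}

Below, good reduction always means good reduction as a hypersurface.

\begin{cor}[Corollary \ref{cor_CM}]
Let $p\ge n+2$ and $d\ge d_0(n,p)$. Let $Y$ be a smooth hypersurface of dimension $n$ and degree $d$ over a number field, with good ordinary reduction at some place above $p$. Then the Galois representation $H^n(Y_{\overline{\mathbb Q}},\mathbb Q_p)$ is not potentially abelian. If $n=1$, the Jacobian of $Y$ does not have complex multiplication over $\overline{\mathbb Q}$.
\end{cor}

The proof has an unramified part and a ramified part. The first follows from a Frobenius twist of the infinitesimal Torelli theorem.

\begin{prop}[Proposition \ref{prop_unram}]
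Let $p$ be odd and $d\ge(n+1)p+1$. For every smooth hypersurface $\cX$ of degree $d$ in $\bP^{n+1}_{W_2(k)}$, the crystalline Frobenius does not preserve $\Fil^1H^n_{\rm dR}(\cX/W_2(k))$.
\end{prop}

The second part is the core of the paper. Normalize the valuation by $v(p)=1$.

\begin{thm}[Theorem \ref{thm_ram}]\label{intro_ram}
Let $p\ge n+2$, let $d$ be large in terms of $n$ and $p$, and suppose that Frobenius is bijective on $H^n(X,\cO_X)$. Let $\tilde f=0$ and $\tilde f+\pi\tilde g=0$ be liftings of $X$, where $\tilde g$ has coefficients in $O$ and $v(\pi)=1/(p-1)$. If they have the same $\Fil^n$, then the reduction of $\tilde g$ has zero Kodaira--Spencer class.
\end{thm}

At this distance the period map is not governed by its derivative, because the $p$-curvature contributes a term of the same size. For abelian varieties the two terms do cancel in certain directions, which accounts for the torsion points of the Serre--Tate torus. To rule out cancellation, we pass to the de Rham complex twisted by $\exp(yf)$, where both terms become multiplication operators. We show that cancellation produces a differential operator with coefficients of bounded degree. Its symbol either kills the Kodaira--Spencer class or imposes linear relations on the Hessian of $f$, and such relations force the Hasse--Witt matrix to be singular. The two parts are combined by means of canonical coordinates $q_{ij}$ as follows.
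\[
\begin{tikzcd}[column sep=tiny]
& \text{quasi-canonical lifting} \arrow[ld,"\text{all }q_{ij}=1"'] \arrow[rd,"\text{some }q_{ij}\ne1"] & \\
\text{lifting over }W \arrow[rd,"\text{Proposition \ref{prop_unram}}"'] & & \text{two Galois conjugate liftings} \arrow[ld,"\text{Theorem \ref{thm_ram}}"] \\
& \text{contradiction} &
\end{tikzcd}
\]

\medskip

We close the introduction with comments on the hypotheses and on earlier work.

A general hypersurface of any degree is ordinary \cite{Ill90}, so Theorem \ref{intro_main} is not vacuous. Ordinarity cannot be dropped from the corollary, since Fermat hypersurfaces of degree prime to $p$ have good reduction and potentially abelian cohomology. They are ordinary when $d$ divides $p-1$, so $d_0$ must depend on $p$. The condition $p\ge n+2$ is a limitation of the proof, and we do not compute $d_0$.

Statements of Andr\'e--Oort or Coleman--Oort type (see \cite{MO13} for a survey and \cite{CO26} for recent work) are about infinite sets of CM points in one moduli space. They do not exclude isolated CM points. Our result excludes them for all large degrees at once, but only under a hypothesis at a fixed prime. In particular, it does not imply Coleman's conjecture.

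The relation between crystalline Frobenius and the obstruction to lifting Frobenius, used in \S\ref{sect_unram}, is known; compare \cite{DO86} for curves and \cite{AZ21,Gra24} for Calabi--Yau varieties. The proof of Proposition \ref{prop_torelli} adapts the usual proof of infinitesimal Torelli, as in \cite{Fle86}. The comparison of a ramified torsion point with a Galois conjugate is modelled on Coleman's work on torsion points of curves \cite{Col87}. The twisted complex is due to Dwork and Katz \cite{Kat68}, and the $p$-curvature of an exponentially twisted connection was used by Ogus--Vologodsky in their proof of the Barannikov--Kontsevich theorem \cite{OV07}.

\section{Preliminaries}

\subsection{Hypersurfaces}\label{subsect_hyp}

Put $N=n+1$, $\bP=\bP^N$ and $S=k[x_0,\dots,x_N]=\bigoplus_a S_a$. Let $X\subseteq\bP$ be a smooth hypersurface with equation $f\in S_d$. We write $f_i=\partial_if$, $f_{ij}=\partial_i\partial_jf$ and
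\[
e=d-N-1,
\]
so that $\omega_X=\cO_X(e)$. We always assume $e\ge1$. For a smooth hypersurface over any base, the Hodge cohomology is locally free and commutes with base change, and the Hodge spectral sequence degenerates \cite[Th\'eor\`eme 1.5]{Del73}.

The normal sequence defines the Kodaira--Spencer map $\ks:S_d\to H^1(X,T_X)$. Its kernel is spanned by $f$ and the forms $x_if_j$. Indeed, $H^0(T_\bP|_X)$ is spanned by the $x_i\partial_j$, because $H^1(\cO_X)\to H^1(\cO_X(1))^{N+1}$ is injective. (The source is zero for $n\ge2$, and for $n=1$ the map is dual to the surjection $S_1\otimes S_{e-1}\to S_e$.)

Let $C:S\to S$ be the additive map such that, for $a\in\{0,\dots,p-1\}^{N+1}$ and $h\in S$, we have $C(x^ah^p)=h$ if all $a_i=p-1$, and $C(x^ah^p)=0$ otherwise. On $H^n(X,\cO_X)=H^N(\bP,\cO(-d))$, Frobenius acts by $\eta\mapsto f^{p-1}\eta^p$. By duality, it is bijective if and only if
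\begin{equation}\label{eq_HW}
C(uf^{p-1})\ne0\quad\text{for all nonzero }u\in S_e .
\end{equation}

\begin{lem}\label{lem_monomial}
Let $e\ge N(p-1)$ and $m\ge0$. Every monomial of degree $e+pm$ is the product of a monomial of degree $e$ and the $p$-th power of a monomial.
\end{lem}

\begin{proof}
If the exponents are $a_i$, then $p\sum\lfloor a_i/p\rfloor\ge e+pm-(N+1)(p-1)>p(m-1)$.
\end{proof}

\subsection{Quasi-canonical liftings}\label{subsect_qc}

Let $H=H^n_{\rm cris}(X/W)[1/p]$, with Frobenius $\varphi$. For a lifting $\cX$ over $O$, we identify $H^n_{\rm dR}(\cX_K/K)$ with $H\otimes_{K_0}K$ by the Berthelot--Ogus isomorphism, which is compatible with cup products. It has the following description in families \cite[\S3]{Kat73}, \cite[\S2]{BO83}. Given a family of liftings over $W[[t_1,\dots,t_s]]$, each element of $H$ extends uniquely to a horizontal section of the Gauss--Manin connection on the open unit polydisc. The isomorphism at a point of the polydisc is evaluation at that point.

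We say that $X$ is \emph{ordinary} if the Newton and Hodge polygons of $H^n_{\rm cris}(X/W)$ agree. In this case \eqref{eq_HW} holds, and $H=\bigoplus_{i=0}^nH_i$, where $H_i$ has slope $i$ and dimension $h^{n-i}(X,\Omega^i_X)$.

\begin{defn}\label{defn_qc}
A lifting of an ordinary $X$ is \emph{quasi-canonical} if $\Fil^1=\bigoplus_{i\ge1}H_i\otimes K$.
\end{defn}

By Poincar\'e duality, this is equivalent to $\Fil^n=H_n\otimes K$.

\section{Unramified Liftings}\label{sect_unram}

Throughout this section $p$ is odd and $d\ge Np+1$, that is, $e\ge N(p-1)$. No ordinarity is assumed. We prove the following.

\begin{prop}\label{prop_unram}
Let $\cX\subseteq\bP^N_{W_2(k)}$ be a smooth hypersurface with special fibre $X$. Then $\varphi(\Fil^1)\not\subseteq\Fil^1$ in $H^n_{\rm dR}(\cX/W_2(k))$.
\end{prop}

\subsection{A Frobenius twist of infinitesimal Torelli}

Let $F$ be the absolute Frobenius morphism.

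\begin{prop}\label{prop_torelli}\leavevmode
\begin{enumerate}
\item If $\xi\in H^1(X,T_X)$ satisfies $\xi\cup\alpha=0$ for all $\alpha\in H^{n-1}(X,\Omega^1_X)$, then $\xi=0$. The same conclusion holds if $\xi$ is killed by all forms of some degree $c\le e$.
\item If $\xi\in H^1(X,F^*T_X)$ satisfies $\xi\cup F^*\alpha=0$ for all $\alpha\in H^{n-1}(X,\Omega^1_X)$, then $\xi=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(\Phi,r)$ be $({\rm id},1)$ in case (1) and $(F,p)$ in case (2). For $a<0$ we have $H^i(\bP,(\Phi^*\Omega^j_\bP)(a))=0$ for all $j$ and all $i\le N-1$. This follows by induction on $j$ from the pullbacks of the sequences
\[
0\to\Omega^j_\bP\to\textstyle\bigwedge^j\big(\cO(-1)^{N+1}\big)\to\Omega^{j-1}_\bP\to0 .
\]
Hence
\begin{equation}\label{eq_vanish}
H^i\big(X,(\Phi^*\Omega^j_\bP)(a)|_X\big)=0\qquad(a<0,\ i\le n-1).
\end{equation}
Put $m=e+(n-1)d$. Since $T_X=\Omega^{n-1}_X(-e)$, suitable twists of the sequences
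\[
0\to\Omega^{j-1}_X(-d)\to\Omega^j_\bP|_X\to\Omega^j_X\to0\qquad(1\le j\le n-1)
\]
splice to a class $\gamma\in{\rm Ext}^{n-1}(T_X,\cO_X(-m))=H^{n-1}(X,\Omega^1_X(-m))$. For $n=1$ it is the isomorphism $T_X\cong\cO_X(-e)$. The map
\[
\cup\,\Phi^*\gamma:H^1(X,\Phi^*T_X)\to H^n(X,\cO_X(-rm))
\]
is a composite of connecting maps, each of which is injective by \eqref{eq_vanish}. By Serre duality, it is therefore enough to show that the linear form on $S_{e+rm}$ defined by $\xi\cup\Phi^*\gamma$ is zero.

This is clear if $r=1$ and $S_c\,\xi=0$. In the other cases, take $\alpha=h\gamma$ with $h\in S_m$. The hypothesis says that the linear form vanishes on $h^rS_e$. These spaces span $S_{e+rm}$, trivially for $r=1$ and by Lemma \ref{lem_monomial} for $r=p$.
\end{proof}

\subsection{Frobenius modulo $p^2$}

\begin{proof}[Proof of Proposition \ref{prop_unram}]
Let $\tilde f$ be the equation of $\cX$, and let $\tilde F$ be the lifting of Frobenius on $\bP^N_{W_2(k)}$ with $x_i\mapsto x_i^p$. Write $\tilde F^*\tilde f=\tilde f^p+p\delta$ with $\delta\in S_{pd}$. Let $\kappa\in H^1(X,F^*T_X)$ be the coboundary of $\delta$ for the sequence
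\[
0\to F^*T_X\to F^*T_\bP|_X\to\cO_X(pd)\to0 .
\]
If $\kappa=0$, then $\tilde F|_{\cX}$ can be modified by a section of $F^*T_\bP|_X$ so that it maps $\cX$ to itself. Its differential divided by $p$ induces the inverse Cartier operator \cite[\S2]{DI87}, so its determinant is a nonzero map $\omega_X^p\to\omega_X$. This is impossible since $e>0$. Thus $\kappa\ne0$.

Let $\mathcal D$ be the divided power envelope of $\cX$ in $\bP^N_{W_2(k)}$, with ideal $\mathcal I$. The complex $\cO_{\mathcal D}\otimes\Omega^\bullet_\bP$, filtered by $\mathcal I^{[r-\bullet]}\otimes\Omega^\bullet_\bP$, computes de Rham cohomology with its Hodge filtration \cite[Theorem 7.2]{BO78}, and $\tilde F^*$ induces $\varphi$. Compose $\tilde F^*$ with the projection to $\cO_{\cX}$. Locally, this sends $\tilde f^{[r]}$ to $(p^r/r!)\delta^r$, which is zero for $r\ge2$ because $p$ is odd. On $\Fil^1$ the composite therefore factors through
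\[
{\rm gr}^1\otimes k=\big[\cO_X(-d)\to\Omega^1_\bP|_X\big]\simeq\Omega^1_X[-1],
\]
and it is given in degree $0$ by $a\mapsto p\,a^p\delta$. So if $\tilde\alpha\in\Fil^1$ has image $\alpha\in H^{n-1}(X,\Omega^1_X)$, then the image of $\varphi(\tilde\alpha)$ in $H^n(\cX,\cO_\cX)$ is $\pm p\,(\kappa\cup F^*\alpha)$. By \S\ref{subsect_hyp}, every $\alpha$ arises in this way, and $p:H^n(X,\cO_X)\to H^n(\cX,\cO_\cX)$ is injective. Now apply Proposition \ref{prop_torelli}(2).
\end{proof}

\section{Ramified Liftings and the Dwork Module}\label{sect_ram}

From now on $p\ge n+2=N+1$. The words \emph{large} and \emph{bounded} refer to constants depending only on $n$ and $p$. This section is devoted to the following theorem.

\begin{thm}\label{thm_ram}
Suppose that $d$ is large and that $X$ satisfies \eqref{eq_HW}. Let $\tilde f,\tilde g\in O[x]_d$ reduce to $f,g$, and let $\pi\in O$ have valuation $1/(p-1)$. If the liftings $\tilde f=0$ and $\tilde f+\pi\tilde g=0$ define the same subspace $\Fil^n\subseteq H\otimes K$, then $\ks(g)=0$.
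\end{thm}

By Bertini's theorem, we may choose coordinates such that each coordinate hyperplane is transversal to $X$. Then $f,f_1,\dots,f_N$ have no common zero in $\bP$: at such a point Euler's identity gives $x_0f_0=0$, hence $x_0=0$, contrary to transversality. So these forms are a regular sequence. Put
\[
J=(f,f_1,\dots,f_N),\qquad J^{[p]}=(f^p,f_1^p,\dots,f_N^p).
\]
Using $J$ in place of the Jacobian ideal allows $p$ to divide $d$. We recall three standard consequences of regularity.
\begin{itemize}
\item[(R1)] The rings $S/J$ and $S/J^{[p]}$ are Gorenstein, with socle degrees $(N+1)d-2N-1$ and $(N+1)pd-Np-N-1$. In such a ring, a form of degree $a$ killed by $S_b$ is zero if $a+b$ is at most the socle degree.
\item[(R2)] If $hf^{p-1}\in J^{[p]}$, then $h\in(f,f_1^p,\dots,f_N^p)$. If $h(f_1\cdots f_N)^{p-1}\in(f,f_1^p,\dots,f_N^p)$, then $h\in J$.
\item[(R3)] The associated graded ring of $S/(f)$ for the ideal $(f_1,\dots,f_N)$ is the polynomial ring $(S/J)[\xi_1,\dots,\xi_N]$, where $\xi_i$ is the class of $f_i$.
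\end{itemize}
We write $B=\{0,\dots,p-1\}^N$. For $b\in B$, the multi-index symbols $x^b$, $\partial^b$ and $\xi^b$ involve only the indices $1,\dots,N$. We put $\nabla f=(f_1,\dots,f_N)$.

\subsection{The Dwork module}

Grade $O[x,y^{\pm1}]$ by $\deg x_i=1$ and $\deg y=-d$, and consider the commuting homogeneous operators
\[
D_i=\partial_i+y\tilde f_i\quad(0\le i\le N),\qquad D_y=\partial_y+\tilde f .
\]
Let $M_O$ be the quotient of $O[x,y^{\pm1}]$ by the sum of the images of $D_1,\dots,D_N,D_y$; the operator $D_0$ is omitted. Put $M=M_O\otimes_Ok$. Classes in either module are denoted by brackets. Multiplication by $x_0$ and by $x_1^p,\dots,x_N^p$ is well defined on $M$. Over $k$ we have the $p$-curvature formulas
\begin{equation}\label{eq_pcurv}
D_i^p=y^pf_i^p,\qquad D_y^p=f^p .
\end{equation}

\begin{lem}\label{lem_dwork}
Each graded piece of $M_O$ is free of finite rank, and $O[x]_{e+1}$ embeds in $M_O$ as a direct summand. If a form $h\in S$ has $[h]=0$ in $M$, then $h\in J$.
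\end{lem}

\begin{proof}
Filter by the degree in $y$. This filtration is bounded below in each graded piece. Both over $O$ and over $k$, the leading terms of $D_1,\dots,D_N,D_y$ form a regular sequence. If the top terms in a sum $\sum_{i\ge1} D_iG_i+D_yG$ cancel, they form a Koszul relation. Since the operators commute, we can then remove these terms without changing the sum. Therefore the associated graded modules of $M$ and $M_O$ are
\[
(S/J)[y^{\pm1}]\quad\text{and}\quad\big(O[x]/(\tilde f,\tilde f_1,\dots,\tilde f_N)\big)[y^{\pm1}].
\]
The ring $O[x]/(\tilde f,\tilde f_1,\dots,\tilde f_N)$ is finite free over $O$. Finally $e+1<d-1$, so $O[x]_{e+1}$ is the lowest step of the filtration in degree $e+1$.
\end{proof}

For the rest of the section we assume the hypotheses of Theorem \ref{thm_ram}. Let $c\in k^\times$ be the reduction of $\pi^{p-1}/p!$, and put
\[
w=yg+c\,y^pg^p .
\]
The two summands represent the Gauss--Manin connection and its $p$-curvature in the direction $g$.

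\begin{lem}\label{lem_lambda}
There is a linear map $\lambda:S_e\to S_{e+1}$ such that $[x_0wu]=[\lambda(u)]$ in $M$ for all $u\in S_e$.
\end{lem}

\begin{proof}
Let $U\subseteq\bP^N_K$ be the complement of $\tilde f=0$, and let $\Omega$ be the standard generator of $\omega_\bP(N+1)$. By \cite{Gri69}, $H^N_{\rm dR}(U)$ is the space of forms $h\Omega/\tilde f^{j+1}$ with $h\in K[x]_{e+jd}$, modulo the span of the forms
\[
(\tilde f\partial_iG-jG\tilde f_i)\,\Omega/\tilde f^{j+1}\qquad(j\ge1,\ 0\le i\le N,\ G\in K[x]_{e+1+(j-1)d}).
\]
The residue map embeds it horizontally in $H\otimes K$, and $\Fil^n$ consists of the residues of the forms with $j=0$. We claim that
\[
\rho:H^N_{\rm dR}(U)\to M_O\otimes K,\qquad h\Omega/\tilde f^{j+1}\mapsto\frac{(-1)^j}{j!}\,[x_0hy^j]
\]
is well defined. The relation given by $D_y$ shows that the formula is unchanged when numerator and denominator are multiplied by $\tilde f$. The exact form above is sent to a multiple of $[x_0D_iG']$, where $G'=Gy^{j-1}$ has degree $e+1$. This is zero for $i\ge1$. It is also zero for $i=0$, since Euler's identity gives
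\[
x_0D_0G'+\sum_{i\ge1}D_i(x_iG')-d\,D_y(yG')=(e+1+N-d)\,G'=0 .
\]

Let $\tilde u\in O[x]_e$. By \S\ref{subsect_qc}, the class of $\tilde u\Omega/(\tilde f+s\tilde g)$ is an analytic function of $s$ on the open unit disc with values in $H^N_{\rm dR}(U)$. By hypothesis, its value at $s=\pi$ is the class of $\tilde u'\Omega/\tilde f$ for some $\tilde u'\in K[x]_e$. Applying $\rho$ to the Taylor series gives the convergent sum
\[
\sum_{j\ge0}\frac{\pi^j}{j!}\,[x_0\tilde u\,(y\tilde g)^j]=[x_0\tilde u'].
\]
Now $v(\pi^j/j!)=s_p(j)\,v(\pi)$, where $s_p(j)$ is the sum of the digits of $j$ in base $p$. By Lemma \ref{lem_dwork}, $\tilde u'\in\tilde u+\pi O[x]_e$. Subtract the term $j=0$, divide by $\pi$, and reduce to $k$. Only the terms in which $j$ is a power of $p$ can survive. Since $p\ge N+1$, we have $g^p\in J$ by (R1), so $g^{p^2}\in J^{[p]}$. By \eqref{eq_pcurv}, the terms with $j\ge p^2$ vanish in $M$. What remains is $[x_0wu]$, where $u$ is the reduction of $\tilde u$. Define $\lambda(u)$ on a basis of $S_e$ as the reduction of $x_0(\tilde u'-\tilde u)/\pi$.
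\end{proof}

\subsection{A differential operator}

The map $\lambda$ is defined on a space of large dimension. We show that it is described by a bounded number of parameters.

\begin{lem}\label{lem_local}
There are forms $c_b\in S_{p+|b|}$, for $b\in B$, such that
\[
x_0^{p-1}\lambda(u)=\sum_{b\in B}(-\partial)^b(c_bu)\quad\text{for all }u\in S_e .
\]
\end{lem}

\begin{proof}
Fix $u\in S_{e-p}$, and for $0\le i,j\le N$ put $r_{ij}=x_j^p\lambda(x_i^pu)-x_i^p\lambda(x_j^pu)$. By Lemma \ref{lem_lambda} we have $[r_{ij}]=0$, so $r_{ij}\in J$. Write
\[
r_{ij}=h^0_{ij}f+\sum_{a=1}^Nh^a_{ij}f_a,\qquad\deg h^a_{ij}\le p-N+1<p .
\]
For distinct $i,j,l$ we have $x_l^pr_{ij}+x_i^pr_{jl}+x_j^pr_{li}=0$. The generators of $J$ satisfy no relation with coefficients of degree less than $d-1$. As $d$ is large, it follows that $x_l^ph^a_{ij}+x_i^ph^a_{jl}+x_j^ph^a_{li}=0$ for each $a$. So $h^a_{ij}\in(x_i^p,x_j^p)$, and $h^a_{ij}=0$ for reasons of degree. Thus all $r_{ij}$ vanish.

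Consequently, for a monomial $u$ of degree $e$, the ratio $\lambda(u)/u$ depends only on the exponents of $u$ modulo $p$. These are determined by the residue $b\in B$ of the exponents of $x_1,\dots,x_N$, and we denote the ratio by $r_b$. Taking $u=x_0^{e-|b|}x^b$ shows that $r_bx^b$ has poles only along $x_0=0$. Taking a monomial in the same class whose exponent of $x_0$ is less than $p$ shows that the pole has order less than $p$. So $x^b\mapsto x_0^{p-1}r_bx^b$ defines an endomorphism of $S$ which is linear over $k[x_0,x_1^p,\dots,x_N^p]$, is homogeneous of degree $p$, and restricts to $x_0^{p-1}\lambda$ on $S_e$. Every such endomorphism is a differential operator of the stated form.
\end{proof}

For $h\in S$ and $G\in S[y]$, the Leibniz rule gives $[-(\partial_ih)G]=[hD_iG]$ for $i\ge1$. Define
\begin{equation}\label{eq_theta}
\Theta=x_0^pw-\sum_{b\in B}c_b\,D_1^{b_1}\cdots D_N^{b_N}(1)=\sum_{j\ge0}\Theta_jy^j,\qquad\Theta_j\in S_{p+jd}.
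\end{equation}
Lemmas \ref{lem_lambda} and \ref{lem_local} show that $[u\Theta]=0$ for $u\in S_e$. By Lemma \ref{lem_monomial},
\begin{equation}\label{eq_exact}
[u\Theta]=0\quad\text{for all }u\in S_{e+pm}\text{ and all }m\ge0 .
\end{equation}
We now remove the test function $u$ from this identity.

\begin{lem}\label{lem_blocks}
For $0\le l\le N-1$, we have
\[
x_0^{p-1}\sum_{j=0}^{p-1}(-1)^jj!\,\Theta_{pl+j}\,f^{p-1-j}\in J^{[p]} .
\]
\end{lem}

\begin{proof}
Consider the $S$-linear map
\[
\Lambda:S[y^{\pm1}]\to S/J^{[p]},\qquad\sum_jG_jy^j\mapsto\sum_{j=0}^{p-1}(-1)^jj!\,G_{pl+j}\,f^{p-1-j}.
\]
It kills $D_y(hy^{pl+j})$ for $h\in S$: the two terms cancel if $1\le j\le p-1$, and for $j=0$ we get $hf^p$. Other powers of $y$ contribute nothing, so $\Lambda\circ D_y=0$. Let $E=(D_1\cdots D_N)^{p-1}$. Since the operators commute, \eqref{eq_pcurv} shows that $\Lambda\circ E$ factors through $M$.

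For $b\in B$ put $b^*=(p-1,\dots,p-1)-b$. We have the operator identity
\begin{equation}\label{eq_weyl}
\sum_{b\in B}x^b\,E\,x^{b^*}=(-1)^N .
\end{equation}
Indeed, in characteristic $p$ the sum $\sum_{a=0}^{p-1}x_i^aD_i^{p-1}x_i^{p-1-a}$ is the $(p-1)$-fold commutator of $D_i^{p-1}$ with $x_i$, which is $(p-1)!=-1$.

Let $h$ be a monomial with $\deg h^p\ge e$. Each monomial $x_0^{p-1}h^px^{b^*}$ is a power of $x_0$ times a monomial of degree $e+pm$ for some $m\ge0$. By \eqref{eq_exact}, $\Lambda E(x^{b^*}x_0^{p-1}h^p\Theta)=0$ for all $b$. Then \eqref{eq_weyl} gives $h^px_0^{p-1}\Lambda(\Theta)=0$. Every monomial of degree $e+(N+1)p$ is divisible by such an $h^p$, so $x_0^{p-1}\Lambda(\Theta)$ is killed by $S_{e+(N+1)p}$. Its degree is at most $(Np-1)d+2p-1$. The sum of the two degrees is at most $Npd$ plus a bounded number, which is less than the socle degree of $S/J^{[p]}$. We conclude by (R1).
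\end{proof}

\subsection{The symbol}

\begin{prop}\label{prop_symbol}
At least one of the following holds.
\begin{enumerate}
\item $x_0^{2p-1}g\in J$.
\item There is a form $Q(\xi_1,\dots,\xi_N)$ of degree $p$ with coefficients in $S_{3p-1}$, whose gradient $\nabla Q=(\partial Q/\partial\xi_a)_a$ is nonzero, such that
\begin{equation}\label{eq_Q}
Q(\nabla f)\equiv c\,x_0^{2p-1}g^p\pmod f .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mu\ge1$ be the least positive integer such that $c_b=0$ for $|b|>\mu$, and put $P(\xi)=\sum_{|b|=\mu}c_b\xi^b$. Write $\mu=pl+j$ with $0\le j<p$. Since $\mu\le N(p-1)$, we have $l\le N-1$. The term of highest degree in $y$ of $D_1^{b_1}\cdots D_N^{b_N}(1)$ is $y^{|b|}(\nabla f)^b$. So \eqref{eq_theta} shows that $\Theta_{pl+j'}=0$ for $j<j'<p$, and that
\[
\Theta_\mu=\begin{cases}x_0^pg-P(\nabla f)&\text{if }\mu=1,\\ c\,x_0^pg^p-P(\nabla f)&\text{if }\mu=p,\\ -P(\nabla f)&\text{otherwise.}\end{cases}
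\]
Multiplying the relation of Lemma \ref{lem_blocks} by $f^j$ gives $x_0^{p-1}\Theta_\mu f^{p-1}\in J^{[p]}$. By (R2),
\begin{equation}\label{eq_top}
x_0^{p-1}\Theta_\mu\in(f,f_1^p,\dots,f_N^p).
\end{equation}

If $\mu=1$, the left side has degree less than $p(d-1)$. It is then a multiple of $f$, and (1) holds.

If $\mu=p$, write $x_0^{p-1}\Theta_p\equiv\sum_ah_af_a^p\pmod f$ with $h_a\in S_{3p-1}$. Then $Q=x_0^{p-1}P+\sum_ah_a\xi_a^p$ satisfies \eqref{eq_Q}. Its gradient is nonzero, because $P\ne0$ and all exponents in $P$ are less than $p$.

In the remaining case, choose $b$ with $|b|=\mu$ and $c_b\ne0$, and multiply \eqref{eq_top} by $(\nabla f)^{b^*}$. Every other term of $P(\nabla f)$ becomes divisible by some $f_a^p$. Thus $x_0^{p-1}c_b(f_1\cdots f_N)^{p-1}\in(f,f_1^p,\dots,f_N^p)$, and $x_0^{p-1}c_b\in J$ by (R2). This is impossible for a nonzero form of bounded degree.
\end{proof}

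\subsection{The Hasse--Witt condition}

We have not yet used \eqref{eq_HW}. It serves to exclude the second alternative.

\begin{lem}\label{lem_annihilator}
Fix an integer $m$. If $d$ is sufficiently large in terms of $n,p,m$ and $X$ satisfies \eqref{eq_HW}, then no nonzero operator $L=\sum_{b\in B}h_b\partial^b$, with $h_b\in S$ of degree at most $m$, kills $f^{p-1}$.
\end{lem}

\begin{proof}
Suppose that $L(f^{p-1})=0$. We may assume that $L$ is homogeneous. Let $A$ be the set of $a\in\{0,\dots,p-1\}^{N+1}$ with $|a|\equiv-d\pmod p$, and write $f^{p-1}=\sum_{a\in A}x^aG_a^p$. Forgetting $a_0$ identifies $A$ with $B$. Since $L$ is a nonzero endomorphism of $S$, linear over $k[x_0,x_1^p,\dots,x_N^p]$, some $L(x^a)$ with $a\in A$ is nonzero. Choose a monomial $h$ such that the forms $r_a=C(hL(x^a))$ are not all zero. Then
\[
\sum_{a\in A}r_aG_a=C\big(hL(f^{p-1})\big)=0 .
\]
The form $u=\sum_{a\in A}r_a^p\prod_{i=0}^Nx_i^{p-1-a_i}$ is nonzero and homogeneous. Its degree is congruent to $e$ modulo $p$ and is bounded in terms of $n,p,m$. Moreover $C(uf^{p-1})=\sum_ar_aG_a=0$. Multiplying $u$ by a power of $x_0^p$ to reach degree $e$ contradicts \eqref{eq_HW}.
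\end{proof}

\begin{prop}\label{prop_hessian}
If $d$ is large and $X$ satisfies \eqref{eq_HW}, then Proposition \ref{prop_symbol}(2) cannot hold.
\end{prop}

\begin{proof}
Write $Q_a=\partial Q/\partial\xi_a$. For $1\le i,j\le N$, the derivation $f_j\partial_i-f_i\partial_j$ kills $f$, $x_0$ and $g^p$. Apply it to \eqref{eq_Q}. The terms obtained by differentiating the coefficients of $Q$ lie in $(f_1,\dots,f_N)^{p+1}$. Hence (R3) gives
\begin{equation}\label{eq_hess}
\sum_{a=1}^NQ_a(\xi)\,(\xi_jf_{ai}-\xi_if_{aj})=0\quad\text{in }(S/J)[\xi].
\end{equation}
Each coefficient of the left side is thus an element of $J$ of degree $d+3p-3$, that is, a combination of $f,f_1,\dots,f_N$ with coefficients of bounded degree.

Suppose that there is a sequence of examples $(k_\nu,f_\nu,Q_\nu)$ with $d_\nu\to\infty$. To do linear algebra with coefficients of bounded degree, we take ultraproducts along a nonprincipal ultrafilter. Let $k^*$ and $S^*$ be the ultraproducts of the $k_\nu$ and the $k_\nu[x]$. Then $S^*$ is a domain with commuting derivations $\partial_i$ satisfying $\partial_i^p=0$, and its elements of bounded degree form the ring $k^*[x]$. Put $\mathbb F=k^*(x_0,\dots,x_N)$ and $\mathbb L={\rm Frac}\,S^*$. The examples define $f\in S^*$ and $Q\in\mathbb F[\xi]$ with $\nabla Q\ne0$. Let $\mathcal V\subseteq\mathbb L$ be the $\mathbb F$-span of $f,f_1,\dots,f_N$. The left side of \eqref{eq_hess} now has coefficients in $\mathcal V$. For $z\in\mathbb F^N$ write $\partial_z=\sum_az_a\partial_a$, and define
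\[
Z=\{z\in\mathbb F^N:\partial_zf_i\in\mathcal V\text{ for }1\le i\le N\},\qquad r=\dim_{\mathbb F}Z .
\]

We first show that $r\ge2$. Let $\ell:\mathbb L/\mathcal V\to\mathbb F$ be a linear form, and let $\Gamma$ be the symmetric matrix $(\ell(f_{ij}))_{1\le i,j\le N}$. By \eqref{eq_hess}, $\xi_j(\Gamma\nabla Q)_i=\xi_i(\Gamma\nabla Q)_j$, so $\Gamma\nabla Q=h\,\xi$ for some $h\in\mathbb F[\xi]$. If $h\ne0$, then $\Gamma$ is invertible, and Euler's identity gives
\[
0=pQ=\xi\cdot\nabla Q=h\;\xi^{\mathsf T}\Gamma^{-1}\xi .
\]
This is impossible because $p$ is odd. So $\Gamma\nabla Q=0$ for every $\ell$, which means that the vector coefficients of $\nabla Q$ lie in $Z$. They do not all lie on one line: if $\nabla Q=h'z$ with $z\in\mathbb F^N$, then $h'\,(\xi\cdot z)=0$ and $\nabla Q=0$. Hence $r\ge2$.

Next, consider
\[
\mathcal V_0=\{h\in\mathcal V:\partial_ih\in\mathcal V\text{ for }1\le i\le N\}.
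\]
Since $\partial_i\partial_zf\equiv\partial_zf_i$ modulo $\mathcal V$, we have $\mathcal V_0=\mathbb Ff+\{\partial_zf:z\in Z\}$, and so $\dim\mathcal V_0\le r+1$. Let $z\in Z$. Then $\partial_z\mathcal V\subseteq\mathcal V$, and for $h\in\mathcal V_0$ we have
\[
\partial_i\partial_zh=\partial_z\partial_ih+\sum_a(\partial_iz_a)\,\partial_ah\in\mathcal V .
\]
So $\partial_z$ preserves $\mathcal V_0$. It therefore preserves the span $\mathcal V_0^{p-1}$ of the products of $p-1$ elements of $\mathcal V_0$. This space contains $f^{p-1}$, and since $r\ge2$,
\[
\dim_{\mathbb F}\mathcal V_0^{p-1}\le\binom{r+p-1}{r}=\prod_{i=1}^r\frac{p-1+i}{i}<p^r .
\]

Let $z_1,\dots,z_r$ be a basis of $Z$. The $p^r$ operators $\partial_{z_1}^{b_1}\cdots\partial_{z_r}^{b_r}$ with $0\le b_i<p$ are linearly independent in $\bigoplus_{b\in B}\mathbb F\partial^b$, because their symbols are independent in $\mathbb F[\xi]/(\xi_1^p,\dots,\xi_N^p)$. They send $f^{p-1}$ into $\mathcal V_0^{p-1}$, so a nonzero combination of them kills $f^{p-1}$. After clearing denominators, its coefficients lie in $k^*[x]$. Thus, for infinitely many $\nu$, the form $f_\nu^{p-1}$ is killed by a nonzero operator whose coefficients have degree bounded independently of $\nu$. This contradicts Lemma \ref{lem_annihilator}.
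\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_ram}]
Propositions \ref{prop_symbol} and \ref{prop_hessian} give $x_0^{2p-1}g\in J$. Any other coordinate can play the role of $x_0$, so $x_i^{2p-1}g\in(f,f_0,\dots,f_N)$ for all $i$. Hence $\ks(g)$ is killed by each $x_i^{2p-1}$, and so by all forms of degree $(N+1)(2p-1)$. As $d$ is large, Proposition \ref{prop_torelli}(1) gives $\ks(g)=0$.
\end{proof}

\section{Quasi-canonical Liftings and Complex Multiplication}

We now combine \S\ref{sect_unram} and \S\ref{sect_ram}. Let $p\ge n+2$, and choose $d_0(n,p)\ge Np+1$ such that Theorem \ref{thm_ram} holds for $d\ge d_0(n,p)$. Let $X$ be ordinary of degree $d\ge Np+1$.

\subsection{Canonical coordinates}

Choose $g_1,\dots,g_s\in S_d$ whose classes form a basis of $\ks(S_d)$. Lift $f$ and the $g_l$ to $W$, and let $\cX_t$ be the hypersurface $\tilde f+\sum_lt_l\tilde g_l=0$ over $R=W[[t_1,\dots,t_s]]$. By \S\ref{subsect_hyp}, the forms $g_l$, $f$ and $x_if_j$ span $S_d$. So by Hensel's lemma, every lifting of $X$ over $O$ becomes a fibre $\cX_\theta$, with $\theta\in\mathfrak m_O^s$, after a linear change of coordinates congruent to the identity.

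\begin{lem}\label{lem_q}
There are elements $q_{ij}\in1+\mathfrak m_R$ with the following properties.
\begin{enumerate}
\item The elements $q_{ij}-1$ generate $R$ topologically over $W$.
\item If $\cX_\theta$ is quasi-canonical, then each $q_{ij}(\theta)$ is a root of unity of $p$-power order.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\sigma$ be the lifting of Frobenius to $R$ with $\sigma(t_l)=t_l^p$. Since $p>n$, the module $\mathcal H=H^n_{\rm dR}(\cX_t/R)$ is an ordinary Hodge $F$-crystal. By \cite[\S1.3]{Del81}, it has sub-$F$-crystals $U_0\subseteq U_1$ such that $U_0$ has slope $0$, the quotient $U_1/U_0$ has slope $1$, and
\[
\mathcal H=U_0\oplus\Fil^1=U_1\oplus\Fil^2 .
\]
Thus $U_1$ is an ordinary Hodge $F$-crystal of level at most one. As $p$ is odd, \cite[Th\'eor\`eme 1.4.2]{Del81} provides bases $a_i$ of $U_0$ and $b_j$ of $U_1\cap\Fil^1$, and elements $q_{ij}\in1+\mathfrak m_R$, such that with $\tau_{ij}=\log q_{ij}$ we have
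\[
\nabla a_i=0,\qquad\varphi a_i=a_i,\qquad\nabla b_j=\sum_id\tau_{ij}\,a_i,\qquad\varphi b_j=pb_j+\sum_i(\sigma\tau_{ij}-p\tau_{ij})\,a_i .
\]

Modulo $\mathfrak m_R$, the $a_i$ and $b_j$ give bases of $H^n(X,\cO_X)$ and $H^{n-1}(X,\Omega^1_X)$. In these bases, $(\partial\tau_{ij}/\partial t_l)_{i,j}$ reduces to the matrix of cup product with $\pm\ks(g_l)$. These $s$ matrices are linearly independent by Proposition \ref{prop_torelli}(1). So the $dq_{ij}$ span the cotangent space of $R/p$, which proves (1).

The section $b_j-\sum_i\tau_{ij}a_i$ is horizontal, and $\varphi$ multiplies it by $p$. It therefore extends a vector of $H_1$. If $\cX_\theta$ is quasi-canonical, its value at $\theta$ lies in $\Fil^1$, and so $\tau_{ij}(\theta)=0$. This proves (2).
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm_main}
Let $p\ge n+2$. An ordinary smooth hypersurface $X$ of dimension $n$ and degree $d\ge d_0(n,p)$ has no quasi-canonical lifting over any finite extension $K$ of $K_0$.
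\end{thm}

\begin{proof}
Suppose that $\cX_\theta$ is quasi-canonical. By Lemma \ref{lem_q}, the $q_{ij}(\theta)$ generate a cyclic group $\langle\zeta\rangle$ of order $p^m$, and the coordinates of $\theta$ lie in $W[\zeta]$. So we may take $K=K_0(\zeta)$.

If $m=0$, the lifting is defined over $W$. The direct summand $\Fil^1$ of $H^n_{\rm dR}(\cX_\theta/W)$ is then stable under $\varphi$, which contradicts Proposition \ref{prop_unram}.

Let $m\ge1$. Since $p$ is odd, there is an automorphism of $K/K_0$ with $\zeta\mapsto\zeta^{1+p^{m-1}}$. It sends $\theta$ to a point $\theta'$, and $\cX_{\theta'}$ is again quasi-canonical. By Lemma \ref{lem_q}(1), the differences $\theta'_l-\theta_l$ generate the same ideal as the differences $q_{ij}(\theta')-q_{ij}(\theta)$. This ideal is generated by $\pi=\zeta^{p^{m-1}}-1$, which has valuation $1/(p-1)$. Therefore the equations of $\cX_\theta$ and $\cX_{\theta'}$ differ by $\pi\tilde g$, where the reduction $g$ of $\tilde g$ is a nontrivial combination of the $g_l$. In particular $\ks(g)\ne0$. But both liftings have $\Fil^n=H_n\otimes K$, which contradicts Theorem \ref{thm_ram}.
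\end{proof}

\begin{cor}\label{cor_CM}
Let $p\ge n+2$ and $d\ge d_0(n,p)$.
\begin{enumerate}
\item Let $\cX$ be a lifting of an ordinary $X$ of degree $d$. No open subgroup of ${\rm Gal}(\overline K/K)$ acts on $V=H^n(\cX_{\overline K},\mathbb Q_p)$ semisimply or through an abelian quotient.
\item Let $Y$ be a smooth hypersurface of dimension $n$ and degree $d$ over a number field, with good ordinary reduction at a place above $p$. Then $H^n(Y_{\overline{\mathbb Q}},\mathbb Q_p)$ is not potentially abelian. If $n=1$, the Jacobian of $Y$ is not of CM type over $\overline{\mathbb Q}$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), after enlarging $K$ we may suppose that the whole Galois group acts in one of these two ways. Since $k$ is algebraically closed, \cite[Theorem 9.6]{BK86} gives a filtration of $V$ with graded pieces $\mathbb Q_p(-i)^{\dim H_i}$. In both cases $V=V_0\oplus V'$, where $V_0$ is trivial of dimension $\dim H_0$. In the abelian case, this follows by taking generalized eigenspaces of an element whose cyclotomic character has infinite order.

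By the crystalline comparison theorem \cite{Tsu99}, the filtered $\varphi$-module $H$ splits accordingly as $H_0\oplus H'$, with $\Fil^1(H_0\otimes K)=0$. The only $\varphi$-stable complement of $H_0$ is $\bigoplus_{i\ge1}H_i$. Hence $\Fil^1\subseteq\bigoplus_{i\ge1}H_i\otimes K$, and equality holds by dimension. This contradicts Theorem \ref{thm_main}.

For (2), apply (1) to the completed maximal unramified extension of the local field at the given place. The last assertion follows because the Tate module of a CM abelian variety is potentially abelian \cite[\S4]{ST68}.
\end{proof}

\begin{rem}
If the absolute ramification index of $K$ is not divisible by $p-1$, then $K$ contains no nontrivial $p$-th root of unity. Only the case $m=0$ then occurs in the proof of Theorem \ref{thm_main}. For such $K$, the theorem holds with the explicit bound $d\ge(n+1)p+1$.
\end{rem}

\end{document}
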